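\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\BMO}{\mathrm{BMO}}
\DeclareMathOperator{\re}{Re}

\title[Multipliers of $q$-Ornstein--Uhlenbeck operators]{A sharp H\"ormander--Mikhlin theorem for $q$-Ornstein--Uhlenbeck operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a spectral multiplier theorem of H\"ormander--Mikhlin type for the $q$-Ornstein--Uhlenbeck operator on the $L^p$-spaces of $q$-Gaussian algebras, for all $-1<q<1$ and $1<p<\infty$. It requires smoothness of order $s>3|1/p-1/2|$, whatever the number of generators, and this threshold is optimal. The theorem holds more generally for the second quantization of any positive self-adjoint operator. In particular, the angle of the $H^\infty$ functional calculus of these operators is zero, which improves the bound $\pi|1/p-1/2|$ of Junge, Le Merdy and Xu.
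\end{abstract}

\maketitle

\section{Introduction}

The Ornstein--Uhlenbeck operator $N$ on a Gaussian space multiplies the $n$th Wiener chaos by $n$. It has few spectral multipliers. Let $1<p<\infty$, $p\ne2$. Then $N$ has a bounded $H^\infty$ functional calculus on $L^p$ for the sector $\Sigma_\theta=\{|\arg z|<\theta\}$ if $\theta>\arcsin|1-2/p|$, and this angle cannot be lowered \cite{GMMST}. Moreover, if the operators $m(tN)$, $t>0$, are uniformly bounded on $L^p$, then $m$ has to be holomorphic in a sector \cite{HMM}. So there is no H\"ormander--Mikhlin theorem for $N$.

The $q$-Gaussian algebras $\Gamma_q(H)$ of Bo\.zejko and Speicher \cite{BS91,BKS97} deform the Gaussian space over a real Hilbert space $H$. The classical case is $q=1$, and $q=0$ gives free semicircular systems. Every positive self-adjoint operator $A$ on $H$ induces a Markov semigroup
$$T_t=\Gamma(e^{-tA})=e^{-tN_A}$$
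on $\Gamma_q(H)$. For $A=1$ this is the $q$-Ornstein--Uhlenbeck semigroup, and $N=N_1$ is the number operator. M. Junge, C. Le Merdy and Q. Xu \cite[Theorem 9.4]{JLMX} proved that $N_A$ has a completely bounded $H^\infty(\Sigma_\theta)$ calculus on $L^p(\Gamma_q(H))$ for $\theta>\pi|1/p-1/2|$. Later C. Kriegler \cite{Kr} recovered the classical sector of analyticity for a class of noncommutative diffusion semigroups. These methods do not distinguish $|q|<1$ from $q=1$, so they cannot pass the classical angle. They leave open what the true angle is for $-1<q<1$, and whether holomorphy is needed at all.

In this paper we answer both questions. Fix a function $\eta\in C_c^\infty((\frac12,2))$ with $\eta\ge0$ and $\sum_{k\in\mathbb Z}\eta(2^{-k}\lambda)=1$ for $\lambda>0$. For $m:(0,\infty)\to\C$ we put $m(0)=0$ and
$$\|m\|_\sigma=\sup_{k\in\mathbb Z}\|\eta\cdot m(2^k\,\cdot\,)\|_{W^{\sigma,2}(\R)}.$$
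We write $C^s(\R)$ for the H\"older space and $\|\cdot\|_{p,\cb}$ for the completely bounded norm of a map on $L^p(\Gamma_q(H))$. Our main result is the following.

\begin{thm}\label{main}
Let $-1<q<1$ and $1<p<\infty$. Let $A$ be a positive self-adjoint operator on a real Hilbert space $H$.
\begin{enumerate}
\item If $\sigma>\frac32$, then $\|m(N_A)\|_{p,\cb}\le C(q,p,\sigma)\,\|m\|_\sigma$.
\item If $s>3\big|\frac1p-\frac12\big|$, then $\|m(N_A)\|_{p,\cb}\le C(q,p,s)\,\|m\circ\exp\|_{C^s(\R)}$.
\item If $H\neq0$, $A=1$ and $0<s<3\big|\frac1p-\frac12\big|$, then the estimate in (2) fails, even for the ordinary operator norm.
\end{enumerate}
The constants depend neither on $H$ nor on $A$.
\end{thm}

Thus for every $-1<q<1$, and even with infinitely many generators, the number operator requires the same smoothness as the Laplacian on $\R^3$. We do not decide the borderline case $s=3|1/p-1/2|$.

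The closest earlier results concern radial multipliers, that is, the case $A=1$, and mostly $p=\infty$. For $q=0$ the completely bounded radial multipliers were determined by C. Houdayer and \'E. Ricard \cite{HR}, following the work of U. Haagerup, T. Steenstrup and R. Szwarc on trees \cite{HSS}. See \cite{MdlS} for hyperbolic groups, and \cite{GPPW,Arh,GLPPWZ} for recent work on radial multipliers of trees and free groups with $p<\infty$. For general $q$, the projection onto the $n$th chaos is known to have completely bounded norm $O(n^2)$ \cite{Av,Wa}, and the difficulty of treating general radial multipliers is pointed out in \cite{ABW}. Summing such bounds over $n$ does not give estimates that are invariant under dilations of $m$. The H\"ormander--Mikhlin theorem of \cite{JMP} has this invariance, but it concerns group algebras and needs a finite-dimensional cocycle.

The proof has two steps. In the first we extend second quantization to complex contractions $w$ and bound the norm of $\Gamma(w)$ by a quantity which measures how far $w$ is from being real. For $q=0$ this is a telescoping argument of the kind used in \cite{HSS,HR}. For general $q$ we use the antipode of the braided tensor algebra \cite{Maj}, which carries the factor $q^{j(j-1)/2}$ on the $j$-particle space. The use of such factors to get convergent expansions on the $q$-Fock space for all $-1<q<1$ is due to A. Miyagawa and R. Speicher \cite{MS}. In the second step we prove an estimate from $L^\infty$ to the semigroup BMO space of M. Junge and T. Mei \cite{JM}. The standard dilation of $T_t$ creates new particles, and we show that at high frequencies $m(N_A)$ is close to a bounded function of a weighted count of these particles. This comparison follows from the first step and the Schwarz lemma.

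Here are some consequences. In 1)--3) we assume $1<p<\infty$.

\begin{cor}\label{consequences}
For all $-1<q<1$ and all $H$ and $A$ the following statements hold.

1) $N_A$ has a completely bounded $H^\infty(\Sigma_\theta)$ functional calculus on $L^p(\Gamma_q(H))$ for every $0<\theta<\pi$.

2) $\|N_A^{iu}\|_{p,\cb}\le C(q,p,s)(1+|u|)^{s}$ for $u\in\R$ and $s>3|1/p-1/2|$.

3) For $x\in L^p(\Gamma_q(H))$ the series $\sum_k\eta(2^{-k}N_A)x$ converges unconditionally in $L^p$. Its sum is $x-E_0x$, where $E_0$ is the conditional expectation onto $\Gamma_q(\ker A)$.

4) $\|e^{-zN_A}\|_{p,\cb}\le C(q)\,|z|/\re z$ for $\re z>0$ and all $1\le p\le\infty$.
\end{cor}

The paper is organized as follows. Section \ref{Prelim} recalls $q$-Gaussians and semigroup BMO. Section \ref{One} treats one variable, where the dimension $3$ is already visible, and proves part (3) of the theorem. Second quantization of complex contractions is the subject of Section \ref{Complex}, and Section \ref{Endpoint} contains the BMO estimate. In Section \ref{Lp} we deduce parts (1) and (2) and the corollary.

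\section{Preliminaries}\label{Prelim}

From now on $-1<q<1$ is fixed, and $0^0=1$. The letters $c$ and $C$ denote positive constants. They may depend on $q$, $\eta$ and the exponents $p,s,\sigma$, but not on Hilbert spaces, on $A$ or on the size of matrices.

\subsection{The $q$-Fock space}
Let $E$ be a complex Hilbert space, and let $\F_\alg(E)$ be the algebraic direct sum of the spaces $E^{\otimes n}$, $n\ge0$, with $E^{\otimes0}=\C\Omega$. The symmetric group acts on $E^{\otimes n}$, and
$$P^{(n)}=\sum_{\pi\in S_n}q^{\mathrm{inv}(\pi)}\pi$$
is positive and invertible \cite{BS91}. The $q$-Fock space $\F_q(E)$ is the completion of $\F_\alg(E)$ for the inner product which equals $\langle P^{(n)}\,\cdot\,,\,\cdot\,\rangle$ on $E^{\otimes n}$ and makes different degrees orthogonal.

An operator on $E^{\otimes n}$ that commutes with $P^{(n)}$ has the same norm and the same adjoint for the $q$-inner product as for the usual one. This applies to the operators that commute with all permutations. It also applies to the reversal $h_1\otimes\dots\otimes h_n\mapsto h_n\otimes\dots\otimes h_1$. Similarly, for a contraction $w:E\to E'$ the operator $F(w)=\bigoplus_nw^{\otimes n}$ is a contraction between the $q$-Fock spaces, and $F(w)^*=F(w^*)$.

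For a subset $I$ of a finite totally ordered set $X$ we put
$$\iota(I,X)=\#\{(i,j)\in I\times(X\setminus I): i>j\},$$
and we write $\iota(I)$ if $X=[n]=\{1,\dots,n\}$. For $0\le\rho<1$ and every $k$ we have the usual bound for Gaussian binomial coefficients,
\begin{equation}\label{binomial}
\sum_{I\subset X,\ |I|=k}\rho^{\iota(I,X)}\le c_\rho:=\prod_{j\ge1}(1-\rho^j)^{-1}.
\end{equation}
If $h=h_1\otimes\dots\otimes h_n$ and $I\subset[n]$, then $h_I$ is the tensor product of the $h_i$, $i\in I$, in increasing order. For $\xi\in\F_\alg(E)$ we denote by $l^*(\xi)$ the bounded operator $\xi'\mapsto\xi\otimes\xi'$ on $\F_q(E)$, and by $l(\xi)$ its adjoint.

\subsection{$q$-Gaussians and second quantization}
We refer to \cite[Section 2]{BKS97} for the following facts. Let $H$ be a real Hilbert space with complexification $H_\C$. The operators $l^*(h)+l(h)$, $h\in H$, generate the von Neumann algebra $\Gamma_q(H)$ on $\F_q(H_\C)$. The vacuum state $\tau$ is a faithful trace, and $x\mapsto x\Omega$ identifies $L^2(\Gamma_q(H))$ with $\F_q(H_\C)$. The element corresponding to $h=h_1\otimes\dots\otimes h_n$ is the Wick product
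\begin{equation}\label{wick}
W(h)=\sum_{I\subset[n]}q^{\iota(I)}\,l^*(h_I)\,l(\bar h_{j_1})\cdots l(\bar h_{j_r}),\qquad I^c=\{j_1<\dots<j_r\}.
\end{equation}
These elements span the $*$-algebra $\mathcal P(H)$ of polynomials in the generators.

For a linear map $w:H_\C\to K_\C$ we define
$$\Gamma(w):\mathcal P(H)\to\mathcal P(K),\qquad \Gamma(w)W(\xi)=W(F(w)\xi).$$
If $w$ is a real contraction, then $\Gamma(w)$ extends to a normal, unital, completely positive and trace-preserving map. This map is a $*$-homomorphism if $w$ is a real isometry, and a conditional expectation if $w$ is a real orthogonal projection.

For general $w$ let $\bar wh=\overline{w\bar h}$. By \eqref{wick}, every $x\in\mathcal P(H)$ is a finite sum $\sum_il^*(\xi_i)l(\xi_i')$ such that, for all $w$,
\begin{equation}\label{normal}
\Gamma(w)x=\sum_il^*(F(w)\xi_i)\,l(F(\bar w)\xi_i').
\end{equation}

Let $A$ be a positive self-adjoint operator on $H$. The generator $N_A$ of $T_t=\Gamma(e^{-tA})$ is a positive self-adjoint operator on $L^2$, which acts on $H_\C^{\otimes n}$ as $\sum_{r=1}^n1^{\otimes(r-1)}\otimes A\otimes1^{\otimes(n-r)}$. We define $m(N_A)$ by the spectral theorem.

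Matrix amplifications of maps and operators are denoted by the same symbols. Thus $\|m(N_A)\|_{p,\cb}$ is the supremum over $n$ of the norms of $m(N_A)$ on $L^p(M_n\otimes\Gamma_q(H))$. By duality,
\begin{equation}\label{dual}
\|m(N_A)\|_{p,\cb}=\|\bar m(N_A)\|_{p',\cb},\qquad \frac1p+\frac1{p'}=1.
\end{equation}

\subsection{Semigroup BMO}
Let $(T_t)$ be a weak$^*$ continuous semigroup of normal, unital, completely positive and trace-symmetric maps on a finite von Neumann algebra $\mathcal M$. For $y\in\mathcal M$ put
$$\|y\|_{\BMO^c}=\sup_{t>0}\big\|T_t(|y-T_ty|^2)\big\|^{1/2},\qquad\|y\|_{\BMO}=\max\{\|y\|_{\BMO^c},\|y^*\|_{\BMO^c}\}.$$
Let $L^p_0$ be the kernel in $L^p(\mathcal M)$ of the conditional expectation onto the fixed points of $(T_t)$. A Markov dilation of $(T_t)$ consists of a tracial von Neumann algebra with an increasing filtration $(\mathcal M_t)$ and trace-preserving $*$-homomorphisms $\pi_t:\mathcal M\to\mathcal M_t$ such that $E_{\mathcal M_r}\pi_t=\pi_rT_{t-r}$ for $r\le t$.

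\begin{thm}[Theorem 5.12 in \cite{JM}]\label{JM}
If $(T_t)$ has a Markov dilation and $2<p<\infty$, then $[\BMO,L^2_0]_{2/p}=L^p_0$, with constants of equivalence depending only on $p$.
\end{thm}

We will apply this to $\Gamma(e^{-tA})$ on $M_n\otimes\Gamma_q(H)$. To get a Markov dilation, choose real isometries $j_t:H\to\tilde H$, $t\in\R$, with $j_r^*j_t=e^{-|t-r|A}$. Then take $\pi_t=\Gamma(j_t)$ and let $\mathcal M_t$ be generated by the ranges of the $\pi_r$, $r\le t$; see \cite{BKS97}.

\section{One variable case}\label{One}

Let $H=\R$ and $A=1$, and write $(a;q)_n=\prod_{k=0}^{n-1}(1-aq^k)$. We can identify $\Gamma_q(\R)$ with $L^\infty([0,\pi],\nu)$, where the generator is $2\cos\vartheta/\sqrt{1-q}$ and
$$d\nu(\vartheta)=\frac{(q;q)_\infty}{2\pi}\,|(e^{2i\vartheta};q)_\infty|^2\,d\vartheta.$$
The normalized $q$-Hermite polynomials
$$h_n(\vartheta)=(q;q)_n^{1/2}\sum_{k=0}^n\frac{e^{i(n-2k)\vartheta}}{(q;q)_k(q;q)_{n-k}}$$
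form a real orthonormal basis of $L^2(\nu)$, and $Nh_n=nh_n$; see \cite{BKS97} and \cite[Section 13.1]{Is}.

\begin{exam}
For $q=0$ we get $d\nu=\frac2\pi\sin^2\vartheta\,d\vartheta$ and $h_n=\sin((n+1)\vartheta)/\sin\vartheta$. These are the zonal harmonics of the three-dimensional sphere.
\end{exam}

\begin{lm}\label{hermite}
We have $h_n(0)\ge c(n+1)$, $\|h_n\|_\infty\le C(n+1)$ and $\|h_n\|_1\ge c$.
\end{lm}

\begin{proof}
The numbers $(q;q)_k$ are positive and converge geometrically to a positive limit. Hence the coefficients of $h_n$ lie between two positive constants, which gives the first two claims. Their total variation in $k$ is also bounded uniformly in $n$. Summation by parts thus gives $|h_n(\vartheta)|\le C/\sin\vartheta$. The density of $\nu$ is at most $C\sin^2\vartheta$. Splitting the integral according to whether $\sin\vartheta\le\delta$, we get
$$1=\int h_n^2\,d\nu\le C\delta+C\delta^{-1}\|h_n\|_1,$$
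and it remains to choose $\delta$ small.
\end{proof}

\begin{prop}\label{sharp}
Let $1<p<\infty$ and $s>0$. If $\|m(N)\|_{L^p(\nu)\to L^p(\nu)}\le C\|m\circ\exp\|_{C^s}$ for all $m$, then $s\ge3|1/p-1/2|$.
\end{prop}

\begin{proof}
By duality we may assume $p<2$. For an integer $R\ge1$ let
$$g=\sum_{n\ge0}g_nh_n,\qquad g_n=e^{-n/R}h_n(0).$$
For $f\in L^\infty(\nu)$ the function $T_{1/R}f$ is continuous, because its expansion converges uniformly, and $\int fg\,d\nu=(T_{1/R}f)(0)$. Since $T_{1/R}$ is a contraction on $L^\infty$, we obtain $\|g\|_1\le1$. Lemma \ref{hermite} gives $\|g\|_2\le CR^{3/2}$. Hence $\|g\|_p\le CR^{3-3/p}$ by H\"older's inequality.

Let $\varepsilon_n$ be independent random signs. By the inequalities of Khintchine and Minkowski,
$$\mathbb E\,\Big\|\sum_{n=R}^{2R}\varepsilon_ng_nh_n\Big\|_1\ge c\,\Big\|\Big(\sum_{n=R}^{2R}g_n^2h_n^2\Big)^{1/2}\Big\|_1\ge c\,\Big(\sum_{n=R}^{2R}g_n^2\|h_n\|_1^2\Big)^{1/2}\ge cR^{3/2}.$$
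Fix signs for which the norm on the left is at least $cR^{3/2}$. Take $\phi\in C_c^\infty((-\frac12,\frac12))$ with $\phi(0)=1$, and let $m(\lambda)=\sum_{n=R}^{2R}\varepsilon_n\phi(\lambda-n)$. The $r$th derivative of $m\circ\exp$ is $O(R^r)$ for each $r$, so that $\|m\circ\exp\|_{C^s}\le CR^s$. Therefore
$$cR^{3/2}\le\|m(N)g\|_p\le CR^{s+3-3/p},$$
and we let $R\to\infty$.
\end{proof}

If $H\ne0$, then $\Gamma_q(H)$ contains a copy of $\Gamma_q(\R)$ which is invariant under $m(N)$. So we have proved part (3) of Theorem \ref{main}.

\section{Second quantization of complex contractions}\label{Complex}

In this section all one-particle spaces are finite-dimensional. Let
$$\mu:\F_\alg(E)\otimes\F_\alg(E)\to\F_\alg(E)$$
be the concatenation of tensors. It preserves the total degree. Sort the permutations in $P^{(n)}$ according to the set of letters which they move to the first $k$ places. This shows that the adjoint of $\mu$ for the $q$-inner products is
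\begin{equation}\label{coproduct}
\mu^*(h_1\otimes\dots\otimes h_n)=\sum_{I\subset[n]}q^{\iota(I)}\,h_I\otimes h_{I^c}.
\end{equation}

For linear operators $X,Y$ on $\F_\alg(E)$ we define the convolution
$$X*Y=\mu(X\otimes Y)\mu^*.$$
It is associative, and $X*Y*Z=\mu_3(X\otimes Y\otimes Z)\mu_3^*$, where $\mu_3$ concatenates three tensors. Its unit is the projection $\epsilon$ onto $\C\Omega$. We write $1$ for the identity operator.

If $Z$ is the rank one operator $\langle\,\cdot\,,\xi'\rangle_q\,\xi$, then
\begin{equation}\label{kernel}
Z*1=l^*(\xi)l(\xi').
\end{equation}
Since $F(w)\mu=\mu(F(w)\otimes F(w))$, we have for $v,w:E\to E'$
\begin{equation}\label{functorial}
F(w)(X*Y)F(v)^*=\big(F(w)XF(v)^*\big)*\big(F(w)YF(v)^*\big).
\end{equation}

The convolution inverse of $1$ is the antipode of the braided tensor algebra \cite{Maj}. We include the short proof.

\begin{lm}\label{antipode}
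Let $S(h_1\otimes\dots\otimes h_j)=(-1)^jq^{j(j-1)/2}\,h_j\otimes\dots\otimes h_1$. Then $S*1=1*S=\epsilon$.
\end{lm}

\begin{proof}
The claim is clear on $\Omega$. Let $n\ge1$ and use \eqref{coproduct}. In $(S*1)(h_1\otimes\dots\otimes h_n)$, the sets $I\not\ni1$ and $I\cup\{1\}$ produce the same tensor with opposite signs. The powers of $q$ agree, because $\iota(I)=\iota(I\cup\{1\})+|I|$ and $\binom{|I|+1}2=\binom{|I|}2+|I|$. So all terms cancel. For $1*S$ we pair $I\not\ni n$ with $I\cup\{n\}$ in the same way.
\end{proof}

The next lemma replaces the inequality $\sum_{k\geq0}p_1\cdots p_k(1-p_{k+1})\le1$ for numbers $0\le p_k\le1$, which is all that is needed for $q=0$.

\begin{lm}\label{potential}
Let $w:E\to E'$ be a contraction and $j\ge1$. Put $G_j(w)=(1-(ww^*)^{\otimes j})^{1/2}$ and
$$V_j(w)=\mu_3\big(F(w)\otimes G_j(w)\otimes1\big):\ \F_q(E)\otimes(E')^{\otimes j}\otimes\F_q(E')\to\F_q(E'),$$
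where the middle factor also carries the $q$-inner product. Then $\|V_j(w)\|^2\le Cj$.
\end{lm}

\begin{proof}
The operator $V_j(w)$ preserves the total degree. So it suffices to bound the positive operator $Y=V_j(w)V_j(w)^*$ on each $(E')^{\otimes n}$. Its norm there equals its spectral radius, which is at most its operator norm for any other norm on this space. We use the $\ell^1$-norm for the basis of words in an orthonormal eigenbasis of $ww^*$.

Let $h$ be such a word, and let $p_1,\dots,p_n\in[0,1]$ be the eigenvalues of its letters. Write $p_I=\prod_{i\in I}p_i$. By \eqref{coproduct},
$$Yh=\sum_{I\subset[n]}\ \sum_{J\subset I^c,\ |J|=j}q^{\iota(I)+\iota(J,I^c)}\,p_I(1-p_J)\ h_I\otimes h_J\otimes h_{(I\cup J)^c}.$$
Thus we have to bound
$$\Sigma=\sum_{I,J}|q|^{\iota(I)+\iota(J,I^c)}\,p_I(1-p_J).$$
Since $I$ and $J$ are disjoint, $\Sigma$ is affine in each $p_i$. We may therefore assume that all $p_i$ are $0$ or $1$. If they all equal $1$, then $\Sigma=0$. Otherwise let $b$ be the least index with $p_b=0$. A pair $(I,J)$ contributes only if $b\notin I$ and $\max J\ge b$.

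Put $X_-=\{1,\dots,b-1\}$, $X_+=\{b+1,\dots,n\}$ and $I_\pm=I\cap X_\pm$, and let $a=|X_-\setminus I_-|$. Every element of $I_+$ is larger than $b\notin I$, so
$$\iota(I)\ge\iota(I_-,X_-)+\iota(I_+,X_+)+|I_+|.$$
The element $\max J$ is larger than the $a$ elements of $X_-\setminus I_-$, and at most $j-1$ of these belong to $J$. Hence $\iota(J,I^c)\ge(a-j+1)_+$. With $\rho=|q|^{1/2}$ we obtain
$$|q|^{\iota(I)+\iota(J,I^c)}\le\rho^{\iota(I_-,X_-)}\,\rho^{\iota(I_+,X_+)}\,\rho^{\iota(J,I^c)}\,\rho^{|I_+|}\,\rho^{(a-j+1)_+}.$$
Now sum over $J$, and then over $I_-$ and $I_+$ of given cardinalities. Three applications of \eqref{binomial} give
\[
\Sigma\le c_\rho^3\sum_{k\ge0}\rho^k\sum_{a\ge0}\rho^{(a-j+1)_+}\le\frac{c_\rho^3}{(1-\rho)^2}\,j.\qedhere
\]
\end{proof}

For $w:H_\C\to K_\C$ with $\|w\|<1$ we define
$$\kappa(w)=\big\|(1-ww^*)^{-1/2}(1-w\bar w^*)(1-\bar w\bar w^*)^{-1/2}\big\|.$$
Note that $\kappa(w)=1$ if $w$ is real, however close $\|w\|$ is to $1$.

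\begin{thm}\label{complex}
If $\|w\|<1$, then $\|\Gamma(w):\mathcal P(H)\to\mathcal P(K)\|_{\cb}\le1+C\kappa(w)$.
\end{thm}

\begin{proof}
Let $x\in\mathcal P(H)$. By \eqref{normal} and \eqref{kernel} there is a finite rank operator $Z$ such that
$$x=Z*1,\qquad\Gamma(w)x=Z'*1,\qquad\text{where } Z'=F(w)ZF(\bar w)^*.$$
Put $\Delta=w\bar w^*$ and $y=F(w)xF(\bar w)^*$. Then $y=Z'*F(\Delta)$ by \eqref{functorial}. Lemma \ref{antipode} and \eqref{functorial} give $F(\Delta)*(F(\Delta)S)=F(\Delta)\epsilon=\epsilon$. Hence $Z'=y*(F(\Delta)S)$. Since also $y*S*1=y$, we arrive at
\begin{equation}\label{expansion}
\Gamma(w)x=y+y*\big((F(\Delta)-1)S\big)*1 .
\end{equation}

The operator $F(\Delta)-1$ vanishes on $\Omega$. For $j\ge1$ define on $K_\C^{\otimes j}$
$$U_j=G_j(w)^{-1}(\Delta^{\otimes j}-1)\,G_j(\bar w)^{-1}.$$
Since $S$ commutes with $G_j(\bar w)$, formula \eqref{expansion} becomes
\begin{equation}\label{stinespring}
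\Gamma(w)x=F(w)xF(\bar w)^*+\sum_{j\ge1}V_j(w)\,(x\otimes U_jS\otimes1)\,V_j(\bar w)^*.
\end{equation}
On each vector of $\F_\alg(K_\C)$ this sum is finite.

We claim that $\|U_j\|\le\kappa(w)$. Since $U_j$ commutes with all permutations, we may work with the usual inner product. Write $1-\Delta=D\,Q\,D'$, where $D=(1-ww^*)^{1/2}$, $D'=(1-\bar w\bar w^*)^{1/2}$ and $\|Q\|=\kappa(w)$. For $1\le r\le j$ put
$$X_r=w^{\otimes(r-1)}\otimes D\otimes1^{\otimes(j-r)},\qquad X_r'=\bar w^{\otimes(r-1)}\otimes D'\otimes1^{\otimes(j-r)}.$$
Telescoping gives $\sum_rX_rX_r^*=G_j(w)^2$, $\sum_rX_r'X_r'^*=G_j(\bar w)^2$ and
$$\sum_{r=1}^jX_r\,(1^{\otimes(r-1)}\otimes Q\otimes1^{\otimes(j-r)})\,X_r'^*=1-\Delta^{\otimes j}.$$
So $-U_j$ is the product of a contractive row, a diagonal matrix of norm at most $\kappa(w)$, and a contractive column. This proves the claim.

The norm of $S$ on $K_\C^{\otimes j}$ is at most $|q|^{j(j-1)/2}$. Formula \eqref{stinespring} also holds with matrix coefficients, so Lemma \ref{potential} yields
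\[
\|\Gamma(w)\|_\cb\le1+C\kappa(w)\sum_{j\ge1}j\,|q|^{j(j-1)/2}.\qedhere
\]
\end{proof}

We will use the following special case. For $u\in\C^d$ we write $u\cdot u=\sum_ku_k^2$.

\begin{cor}\label{diagonal}
Let $(e_i)$ be an orthonormal basis of $H$, let $K=H\otimes\R^d$, and let $we_i=e_i\otimes u^{(i)}$ with $u^{(i)}\in\C^d$ and $|u^{(i)}|<1$. Then
$$\|\Gamma(w)\|_\cb\le C\max_i\frac{|1-u^{(i)}\cdot u^{(i)}|}{1-|u^{(i)}|^2}.$$
\end{cor}

\begin{proof}
The operator in the definition of $\kappa(w)$ is block diagonal. For the block corresponding to a column vector $u=u^{(i)}$ it equals
$$Q=(1-uu^*)^{-1/2}(1-u\bar u^*)(1-\bar u\bar u^*)^{-1/2}.$$
From $(1-uu^*)^{-1}=1+uu^*/(1-|u|^2)$ we get
$$(1-\bar uu^*)(1-uu^*)^{-1}(1-u\bar u^*)=1-\bar u\bar u^*+\frac{(u-\bar u)(u-\bar u)^*}{1-|u|^2}.$$
So $Q^*Q-1$ is positive and of rank at most one. Consequently
$$1\le\|Q\|=|\det Q|=\frac{|1-u\cdot u|}{1-|u|^2},$$
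and Theorem \ref{complex} applies.
\end{proof}

\section{An endpoint estimate}\label{Endpoint}

In this section $H$ is finite-dimensional and $A$ is invertible. We fix an orthonormal basis of $H$ with $Ae_i=\lambda_ie_i$, $\lambda_i>0$. The letter $x$ denotes an element of $M_n\otimes\mathcal P(H)$, unless stated otherwise.

For $\re z>0$ we put $\Lambda(z)=|z|/\re z$. Integrating the derivative of $\lambda\mapsto e^{-2z\lambda}$ gives
\begin{equation}\label{stolz}
|1-e^{-2z\lambda}|\le\Lambda(z)\,(1-e^{-2\lambda\re z}),\qquad\lambda>0.
\end{equation}
So Corollary \ref{diagonal} with $d=1$ implies
\begin{equation}\label{analytic}
\|e^{-zN_A}x\|\le C\Lambda(z)\|x\|.
\end{equation}

Fix $t>0$ and consider the real isometry
$$v:H\to H\oplus H,\qquad vh=e^{-tA}h\oplus(1-e^{-2tA})^{1/2}h.$$
Let $\alpha=\Gamma(v)$, and let $J:\F_q(H_\C)\to\F_q(H_\C\oplus H_\C)$ be the isometry induced by the inclusion of the first summand. For $\xi'\in\F_\alg(H_\C\oplus H_\C)$ we have
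\begin{equation}\label{annihilate}
l(\xi')J=J\,l(J^*\xi').
\end{equation}
This follows by taking adjoints in $J^*l^*(\xi')=l^*(J^*\xi')J^*$. Together with \eqref{normal} it gives $J^*\alpha(x)J=T_tx$. Since $\alpha$ is a $*$-homomorphism,
\begin{equation}\label{module}
\|T_t(|x|^2)\|^{1/2}=\|\alpha(x)J\|.
\end{equation}

We also introduce the operator
$$B=0\oplus A(1-e^{-2tA})^{-1}$$
on $H\oplus H$. Let $\mathcal N$ be the positive self-adjoint operator on $\F_q(H_\C\oplus H_\C)$ with $e^{-z\mathcal N}=F(e^{-zB})$. It counts, with weights, the particles in the second summand. We regard $\mathcal N$ as an operator on the Fock space and not as a map on the algebra. Hence bounded functions of $\mathcal N$ are controlled by the spectral theorem. The next proposition says that $\mathcal N$ can replace $N_A$ at times much shorter than $t$.

\begin{prop}\label{comparison}
For $\re z>0$ we have
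$$\big\|\alpha(e^{-zN_A}x)J-e^{-z\mathcal N}\alpha(x)J\big\|\le C\Lambda(z)\min\Big\{1,\ \Lambda(z)\Big(\frac{\re z}t\Big)^{1/2}\Big\}\,\|x\|.$$
\end{prop}

\begin{proof}
Write $r=\re z$, $\Lambda=\Lambda(z)$ and $R=\Lambda^{-1}\sqrt{t/(3r)}$. The left-hand side is at most $C\Lambda\|x\|$ by \eqref{analytic}. This settles the case $R<1$, so we assume $R\ge1$.

For $\lambda>0$ put $a=e^{-t\lambda}$ and $b=\sqrt{1-a^2}$. For $\zeta\in\C$ let
$$u_\lambda(\zeta)=e^{-z\lambda}\big(a\,e^{\beta},\ b\,e^{-\beta a^2/b^2}\big)\in\C^2,\qquad\text{where }\beta=\zeta z\lambda.$$
Define $w_\zeta:H_\C\to H_\C\otimes\C^2=H_\C\oplus H_\C$ by $w_\zeta e_i=e_i\otimes u_{\lambda_i}(\zeta)$. Since
$$u_\lambda(0)=e^{-z\lambda}(a,b),\qquad u_\lambda(1)=(a,\ b\,e^{-z\lambda/b^2}),$$
we have $w_0=ve^{-zA}$ and $w_1=e^{-zB}v$.

Clearly $\Gamma(w_0)x=\alpha(e^{-zN_A}x)$. The maps $\bar w_1$ and $v$ have the same first component $e^{-tA}$, and $F(e^{-zB})J=J$. By \eqref{annihilate} we get, for all $\xi,\xi'\in\F_\alg(H_\C)$,
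\begin{align*}
l^*(F(w_1)\xi)\,l(F(\bar w_1)\xi')J&=l^*(F(w_1)\xi)\,J\,l(F(e^{-tA})\xi')\\
&=F(e^{-zB})\,l^*(F(v)\xi)\,l(F(v)\xi')J.
\end{align*}
So \eqref{normal} gives $\Gamma(w_1)(x)J=e^{-z\mathcal N}\alpha(x)J$. It is therefore enough to estimate $\|\Gamma(w_1)x-\Gamma(w_0)x\|$.

Let $|\zeta|\le R$ and put $\delta=\sqrt{r/(3t)}$. Then $|\beta|\le\delta t\lambda$, and $R\geq 1$ implies $\delta\le\frac13$. The entire function
$$\phi(\gamma)=a^2e^{2\gamma}+b^2e^{-2\gamma a^2/b^2}$$
satisfies $\phi(0)=1$ and $\phi'(0)=0$. For $|\gamma|\le\delta t\lambda$ we have
$$|2\gamma|\le t\lambda,\qquad|2\gamma a^2/b^2|\le\frac{2\delta t\lambda}{e^{2t\lambda}-1}\le\delta.$$
On this disc, therefore,
$$|\phi''(\gamma)|\le4a+\frac{8a^4}{b^2}\le\frac{12a}{b^2}=\frac6{\sinh t\lambda}\le\frac6{t\lambda}.$$
By Taylor's formula, $|\phi(\gamma)-1|\le3\delta^2t\lambda=r\lambda$ on the same disc.

For $u=u_\lambda(\zeta)$ we have $|u|^2=e^{-2r\lambda}\phi(\re\beta)$ and $u\cdot u=e^{-2z\lambda}\phi(\beta)$. Hence
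$$|u|^2\le e^{-2r\lambda}(1+r\lambda)\le e^{-r\lambda}$$
and, by \eqref{stolz},
$$|1-u\cdot u|\le\Lambda(1-e^{-2r\lambda})+r\lambda e^{-2r\lambda}\le3\Lambda(1-e^{-r\lambda}).$$
Corollary \ref{diagonal} now shows that $\|\Gamma(w_\zeta)x\|\le C\Lambda\|x\|$ for $|\zeta|\le R$. Since $x$ is a polynomial, $\zeta\mapsto\Gamma(w_\zeta)x$ is an entire function with values in a finite-dimensional space. The Schwarz lemma gives
$$\|\Gamma(w_1)x-\Gamma(w_0)x\|\le2C\Lambda R^{-1}\|x\|,$$
which is the assertion.
\end{proof}

For a function $m$ on $(0,\infty)$ let $m_k=\eta(2^{-k}\,\cdot\,)\,m$. For a finite set $\mathcal K\subset\mathbb Z$ let $m_{\mathcal K}=\sum_{k\in\mathcal K}m_k$. If $\sigma>\frac12$, then
\begin{equation}\label{sup}
\|m_{\mathcal K}\|_\infty\le\|m\|_\infty\le C\|m\|_\sigma
\end{equation}
by the Sobolev embedding theorem.

\begin{thm}\label{bmo}
Let $\sigma>\frac32$. For every finite $\mathcal K\subset\mathbb Z$ and every $x\in M_n\otimes\Gamma_q(H)$ we have
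$$\|m_{\mathcal K}(N_A)x\|_{\BMO}\le C\|m\|_\sigma\|x\|.$$
\end{thm}

\begin{proof}
The eigenvalues of $N_A$ have finite multiplicities and tend to infinity. So $m_{\mathcal K}(N_A)$ is a normal map of finite rank with values in the polynomials. By Kaplansky's density theorem we may assume that $x$ is a polynomial. Since $(m_{\mathcal K}(N_A)x)^*=\bar m_{\mathcal K}(N_A)x^*$, it suffices to treat the column norm. We normalize $\|m\|_\sigma=\|x\|=1$ and fix $t>0$. By \eqref{module} we have to show that
\begin{equation}\label{goal}
\big\|\alpha\big((1-T_t)\,m_{\mathcal K}(N_A)x\big)J\big\|\le C.
\end{equation}

Let $g_k(u)=e^u\eta(u)m(2^ku)$, extended by zero to $\R$, and write $g_k(u)=\int\hat g_k(\omega)e^{i\omega u}d\omega$. Then for all $\lambda\ge0$
\begin{equation}\label{fourier}
m_k(\lambda)=\int_\R\hat g_k(\omega)\,e^{-z_k(\omega)\lambda}\,d\omega,\qquad z_k(\omega)=2^{-k}(1-i\omega).
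\end{equation}
Note that $\re z_k(\omega)=2^{-k}$ and $\Lambda(z_k(\omega))=\langle\omega\rangle:=\sqrt{1+\omega^2}$. Choose $0<\varepsilon\le1$ with $\sigma>\frac32+\varepsilon$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{weighted}
\int_\R|\hat g_k(\omega)|\,\langle\omega\rangle^{1+\varepsilon}d\omega\le C\|g_k\|_{W^{\sigma,2}}\le C.
\end{equation}

Consider first the $k$ with $2^kt<1$. The function $(1-e^{-t\lambda})m_k(\lambda)$ has a representation of the form \eqref{fourier}, with $g_k(u)$ replaced by $(1-e^{-2^ktu})g_k(u)$. On the support of $\eta$, each derivative of the extra factor, including the one of order zero, is $O(2^kt)$. So the new function has Sobolev norm at most $C2^kt$. By \eqref{analytic} and the first inequality in \eqref{weighted},
$$\|(1-T_t)\,m_k(N_A)x\|\le C2^kt.$$
These terms contribute at most $C$ to \eqref{goal}.

Now let $\mathcal K'=\{k\in\mathcal K:2^kt\ge1\}$ and $x'=x-T_tx$, so that $\|x'\|\le2$. We apply \eqref{fourier} to both $N_A$ and $\mathcal N$. Proposition \ref{comparison}, the inequality $\min\{1,\xi\}\le\xi^\varepsilon$ for $\xi>0$, and \eqref{weighted} give
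\begin{align*}
\big\|\alpha(m_k(N_A)x')J-m_k(\mathcal N)\alpha(x')J\big\|&\le C\int_\R|\hat g_k(\omega)|\,\langle\omega\rangle^{1+\varepsilon}(2^kt)^{-\varepsilon/2}d\omega\\
&\le C(2^kt)^{-\varepsilon/2}.
\end{align*}
Summing over $k\in\mathcal K'$, we obtain
$$\big\|\alpha(m_{\mathcal K'}(N_A)x')J\big\|\le C+\big\|m_{\mathcal K'}(\mathcal N)\,\alpha(x')J\big\|\le C+2\|m_{\mathcal K'}\|_\infty.$$
Together with \eqref{sup} this proves \eqref{goal}.
\end{proof}

\section{Multipliers on $L^p$}\label{Lp}

It remains to interpolate and to remove the assumptions on $H$ and $A$. We will repeatedly use that, for $2\le p\le\infty$, the closed balls of $L^p$ are closed in $L^2$.

\begin{lm}\label{limit}
Let $2\le p\le\infty$, and let $m$ be bounded and continuous on $[0,\infty)$. Suppose that $\|m(N_A)\|_{p,\cb}\le C_0$ whenever $H$ is finite-dimensional and $A$ is invertible. Then this bound holds for all $H$ and $A$.
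\end{lm}

\begin{proof}
Assume first that the spectrum of $A$ is a finite subset of $(0,\infty)$. Then $H$ is the directed union of its finite-dimensional $A$-invariant subspaces $H'$. The conditional expectations $E_{H'}$ onto $\Gamma_q(H')$ commute with $m(N_A)$ and converge strongly to the identity on $L^2$. Since $\|m(N_A)E_{H'}x\|_p\le C_0\|x\|_p$, the bound follows.

For general $A$, choose Borel functions $f_k:[0,\infty)\to(0,\infty)$, each with finitely many values, such that $f_k(\lambda)\to\lambda$ pointwise. Let $A_k=f_k(A)$. We apply the spectral theorem to the commuting copies of $A$ on each $H_\C^{\otimes n}$. By the continuity of $m$, it shows that $m(N_{A_k})\to m(N_A)$ strongly there. These operators are uniformly bounded on $L^2$, so they converge strongly on $L^2$, and the bound passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (3) was proved in Section \ref{One}. For (1) and (2), the case $p=2$ is the spectral theorem, and by \eqref{dual} we may assume $2<p<\infty$.

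Let $\sigma>\frac32$. Suppose first that $H$ is finite-dimensional and $A$ is invertible. The map $m_{\mathcal K}(N_A)$ sends $L^2$ to $L^2_0$ with norm at most $\|m\|_\infty$. By Theorems \ref{bmo} and \ref{JM} and complex interpolation,
$$\|m_{\mathcal K}(N_A)\|_{p,\cb}\le C\|m\|_\infty^{2/p}\,\|m\|_\sigma^{1-2/p}.$$
The function $m_{\mathcal K}$ is continuous on $[0,\infty)$, so Lemma \ref{limit} extends this to all $H$ and $A$. As $\mathcal K$ increases to $\mathbb Z$, we have $m_{\mathcal K}\to m$ pointwise and boundedly on $[0,\infty)$. Hence $m_{\mathcal K}(N_A)\to m(N_A)$ strongly on $L^2$, and
\begin{equation}\label{interpolated}
\|m(N_A)\|_{p,\cb}\le C\|m\|_\infty^{2/p}\,\|m\|_\sigma^{1-2/p}.
\end{equation}
With \eqref{sup} this proves (1).

For (2), let $f=m\circ\exp$ and $\|f\|_{C^s}=1$. Let $f=\sum_{j\ge0}f_j$ be the usual inhomogeneous Littlewood--Paley decomposition on $\R$. It converges uniformly, and
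$$\|f_j^{(r)}\|_\infty\le C2^{j(r-s)},\qquad r=0,1,2.$$
Put $m^{(j)}=f_j\circ\log$. Uniformly in $k$, the function $\eta\cdot m^{(j)}(2^k\,\cdot\,)$ has norm $O(2^{-js})$ in $L^2(\R)$ and $O(2^{j(2-s)})$ in $W^{2,2}(\R)$. Therefore $\|m^{(j)}\|_\sigma\le C2^{j(\sigma-s)}$ for $\frac32<\sigma\le2$, and \eqref{interpolated} yields
$$\|m^{(j)}(N_A)\|_{p,\cb}\le C\,2^{j(\sigma(1-2/p)-s)}.$$
Since $s>\frac32(1-\frac2p)$, we can choose $\sigma$ such that the exponent is negative. Summing over $j$ proves (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
1) If $m\in H^\infty(\Sigma_\theta)$, then $m\circ\exp$ is bounded and holomorphic on a strip. Cauchy's estimates bound its $C^2$-norm by a multiple of $\|m\|_{H^\infty(\Sigma_\theta)}$ depending only on $\theta$. So part (2) of Theorem \ref{main} applies.

2) The $C^s$-norm of $\xi\mapsto e^{iu\xi}$ is at most $C(1+|u|)^s$.

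3) By Theorem \ref{main}, the sums $\sum_{k\in\mathcal K}\eta(2^{-k}N_A)$ are bounded on $L^p$ uniformly in $\mathcal K$, for every $1<p<\infty$. For $x\in\Gamma_q(H)$ the series converges unconditionally in $L^2$ to $x-E_0x$. By H\"older's inequality it does so in each $L^p$, and the claim follows by density.

4) For $p=\infty$ this follows from \eqref{analytic}, Kaplansky's density theorem and Lemma \ref{limit}. The other cases follow by duality and interpolation.
\end{proof}

\begin{rem}
The constants cannot remain bounded as $q\to1$. Indeed, for $p=4$ and a polynomial $x$ in one variable, the estimates of Theorem \ref{main} are inequalities between moments. With bounded constants they would pass to the Gaussian limit, and this would contradict the optimality of the angle in \cite{GMMST}.
\end{rem}

\end{document}
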